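# Horosphere closures and quasi-minimizing rays in covers of closed hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In an abelian cover of a closed hyperbolic $d$-manifold, every proper horosphere closure is the union of at most one uniform horoball and countably many horospheres. Its Hausdorff dimension is $d-1$ or $d$. In any infinite regular cover, the non-horospherical limit set has Hausdorff dimension equal to the volume growth rate of the cover. These results extend theorems of Farre, Landesberg and Minsky on $\mathbb Z$-covers of surfaces.

## 1. Introduction

Let $\mathbb H$ be hyperbolic $d$-space, $d\ge2$. Let $M_0=\Gamma_0\backslash\mathbb H$ be a closed oriented manifold and $M=\Gamma\backslash\mathbb H$ an infinite regular cover with $\Gamma\ne1$. Write $\rho$ and $\rho_M$ for distance in $\mathbb H$ and $M$, $\ell(\gamma)$ for translation length, and $g_t$ for the geodesic flow. For a unit vector $x$, let $x(t)$ be the base point of $g_tx$ and let $W(x)$ be its stable horosphere in the unit tangent bundle.

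A vector $x\in T^1M$ is *quasi-minimizing* if $t-\rho_M(x(0),x(t))$ is bounded for $t\ge0$. Let $\mathcal Q$ be the set of these vectors. The forward endpoints of their lifts form the non-horospherical limit set $\Lambda_{\rm nh}\subset\partial\mathbb H$. By Eberlein and Dal'bo [Eb, Da], $W(x)$ is dense in $T^1M$ if and only if $x\notin\mathcal Q$.

### Previous results

For $\mathbb Z$-covers of surfaces, Farre, Landesberg and Minsky [FLM1] proved three results that we extend.

- Quasi-minimizing rays accumulate exactly on the chain recurrent part of a stretch lamination.
- $\dim_H\Lambda_{\rm nh}=0$.
- For covers built from minimal, weakly mixing interval exchanges, all proper horocycle closures are uniform horoballs.

In [FLM2] they classified horocycle closures in all $\mathbb Z$-covers of closed surfaces. Proper closures have dimension $1$ if the lamination is a multicurve, and dimension $2$ otherwise. For $\mathbb Z$-covers with $d\ge3$ they treated the multicurve case, which includes Rudd's examples [Ru], and obtained partial results for laminations with finitely many leaves. The general case was left open because their proofs use the structure theory of laminations on surfaces. Without symmetry, every dimension in $(1,2)$ occurs [DFLM].

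A sequel on horocycles in abelian covers is cited as in preparation in [BF]. I have not seen it, and it may overlap with the case $d=2$ below.

### New results

The Busemann function of $x\in\mathcal Q$ is
$$B_x(p)=\lim_{t\to\infty}\big(\rho_M(p,x(t))-t\big).$$
A *uniform horoball* is a nonempty set of the form
$$\mathcal H(f)=\{y\in T^1M: f(y(t))\le -t\text{ for all }t\ge0\},$$
where $f:M\to\mathbb R$ is 1-Lipschitz. The horoballs of [FLM1] have this form. A uniform horoball is a union of horospheres and is invariant under $g_t$ for $t\geq0$, so it has dimension at least $d$.

Call $x$ *eventually periodic* if its ray projects to a ray asymptotic to a closed geodesic of $M_0$, and *aperiodic* otherwise.

**Theorem A.** *Suppose that $\Gamma_0/\Gamma$ is abelian, of any rank, and let $x\in\mathcal Q$.*

1. *If $x$ is aperiodic, then $\overline{W(x)}=\mathcal H(B_x)$.*
2. *If $x$ is eventually periodic, then $\overline{W(x)}$ is the union of at most one uniform horoball and countably many horospheres. It lies in $\mathcal H(B_x)$ and contains every aperiodic vector of $\mathcal H(B_x)$.*
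3. *For $y\in\mathcal Q$, we have $\overline{W(x)}=\overline{W(y)}$ if and only if $B_x=B_y$.*
4. *The Hausdorff dimension of $\overline{W(x)}$ is $d$ if it contains a uniform horoball, and $d-1$ otherwise.*

Thus every horosphere closure has dimension $d-1$, $d$ or $2d-1$. Part 4 uses the next theorem, which allows any deck group. Put
$$v(M)=\limsup_{R\to\infty}\frac1R\log\sup_{p\in M}\operatorname{vol}\operatorname{Ball}_M(p,R).$$

**Theorem B.** *For every infinite regular cover $M$ of $M_0$, the Hausdorff and packing dimensions satisfy*
$$\dim_H\Lambda_{\rm nh}=\dim_P\Lambda_{\rm nh}=v(M).$$
*In particular, they vanish if and only if the deck group has subexponential growth. The bound $\dim_P\Lambda_{\rm nh}\le v(M)$ holds for every complete noncompact hyperbolic manifold with injectivity radius bounded below.*

Next let $\varphi:\Gamma_0\to\mathbb R$ be a homomorphism with $\sup_{\gamma\ne1}\varphi(\gamma)/\ell(\gamma)=1$. Choose a 1-Lipschitz function $\tau:\mathbb H\to\mathbb R$ with $\tau\circ\gamma=\tau+\varphi(\gamma)$. One example is $\tau(p)=\inf_\gamma(\rho(p,\gamma o)+\varphi(\gamma))$, for a base point $o$. Define three subsets of $T^1M_0$, using lifts to $\mathbb H$:

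- $\mathcal L$ consists of the vectors along whose entire geodesic $\tau$ increases at unit speed.
- $\lambda_\varphi$ is the chain recurrent set of the flow on $\mathcal L$.
- $\mathcal Q_\varphi$ consists of the $y$ for which $t-\tau(y(t))$ is bounded on $t\ge0$.

Let $\mathcal K$ be the compact convex set of homomorphisms $\psi:\Gamma_0\to\mathbb R$ that vanish on $\Gamma$ and satisfy $\psi\le\ell$.

**Theorem C.**

1. *The set $\mathcal L$ has box dimension $1$ and zero topological entropy. Moreover, $\lambda_\varphi=\bigcup_{y\in\mathcal Q_\varphi}\omega(y)$.*
2. *In Theorem A(2), suppose a lift of $x$ ends at the attracting fixed point of $\theta\in\Gamma_0$. Then $F=\{\psi\in\mathcal K:\psi(\theta)=\ell(\theta)\}$ is nonempty. For any $\varphi$ in its relative interior, $\overline{W(x)}$ is a countable union of horospheres if and only if $\lambda_\varphi$ is a finite union of closed orbits.*

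**Corollary D.** *Let $M$ be a $\mathbb Z$-cover, in any dimension, and write $\mathcal K=[-\varphi,\varphi]$. If $\lambda_\varphi$ is a multicurve, every proper horosphere closure is a countable union of horospheres. Otherwise every proper closure contains a uniform horoball and has dimension $d$.*

These results concern the unit tangent bundle, not the frame bundle. For $\mathbb Z$-covers of surfaces, [FLM2] also gives finer information, such as the depth of the countable part.

Both main proofs replace planar topology by a rank obstruction. In each, failure of the conclusion produces an almost triangular matrix of inner products whose rank is too large.

## 2. The light cone

We use the classical linear model. Let $\langle u,u'\rangle=u_0u_0'-\sum_{i=1}^du_iu_i'$. Realize $\mathbb H$ as the upper unit hyperboloid, so that $\cosh\rho(p,q)=\langle p,q\rangle$, and let $\mathcal C$ be the future light cone without $0$.

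For $x=(p,e)\in T^1\mathbb H$, put $x^\pm=p\pm e\in\mathcal C$. Then
$$\langle x^+,x^-\rangle=2,\qquad (g_tx)^\pm=e^{\pm t}x^\pm,\qquad x(t)=\tfrac12(e^tx^++e^{-t}x^-).$$
The map $x\mapsto x^+$ is open, and its fibres are the stable horospheres. Using the same letters for vectors in $T^1M$ and their lifts, we obtain
$$y\in\overline{W(x)}\iff y^+\in\overline{\Gamma x^+},\qquad B_x(p)=\inf_{\gamma\in\Gamma}\log\langle p,\gamma x^+\rangle .$$
Closures of orbits are taken in $\mathbb R^{d+1}$. In particular, $x\in\mathcal Q$ if and only if $0\notin\overline{\Gamma x^+}$.

**Lemma 2.1.** *Let $E\subset\mathcal C$ be nonempty, $\Gamma$-invariant and closed in $\mathbb R^{d+1}$. Put $f_E(p)=\min_{u\in E}\log\langle p,u\rangle$. Then $y\in\mathcal H(f_E)$ if and only if $y^+\in[1,\infty)E$.*

*Proof.* One direction follows from $\langle y(t),y^+\rangle=e^{-t}$. Conversely, if $y\in\mathcal H(f_E)$, there are $u_t\in E$ with
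$$e^t\langle y^+,u_t\rangle+e^{-t}\langle y^-,u_t\rangle\le2e^{-t}.$$
Both terms are nonnegative, so $\langle y^+,u_t\rangle\to0$ and $\langle y^-,u_t\rangle\le2$. Thus $u_t$ is bounded, and any accumulation point is a point of $E$ of the form $sy^+$ with $0<s\le1$. ∎

**Lemma 2.2.** *Suppose that $a_n\to a$ and $b_n\to b$ in $T^1\mathbb H$, that $T_n\to\infty$, and that isometries $f_n$ satisfy $f_nb_n=g_{T_n}a_n$. Then, as linear maps,*
$$e^{-T_n}f_n\to\tfrac12\langle b^-,\cdot\rangle\,a^+.$$

*Proof.* We have $f_nb_n^\pm=e^{\pm T_n}a_n^\pm$. Also, $f_n$ is an isometry between the negative definite spaces $\{b_n^+,b_n^-\}^\perp$ and $\{a_n^+,a_n^-\}^\perp$. ∎

## 3. Proof of Theorem B

For the upper bound, let $M=\Gamma\backslash\mathbb H$ be any noncompact manifold with injectivity radius bounded below. For a $\Gamma$-invariant 1-Lipschitz function $\tau$, the *slack* of a segment $[p,q]$ is, following [FLM2],
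$$S(p,q)=\rho(p,q)-\tau(q)+\tau(p).$$
Slack is nonnegative, satisfies the triangle inequality, and is additive along geodesics.

Let $P\subset\mathbb H$ be the preimage of a maximal 1-separated subset of $M$. It is 1-dense and uniformly discrete. Given $\tau$ and $p\in P$, count the $q\in P$ for which some segment of length $T$ and slack at most $\eta$ starts within $1$ of $p$ and ends within $1$ of $q$. Let $N(T,\eta)$ be the maximum of this count over all $\tau$ and $p$, and set
$$N(T)=\min_{\eta>0}N(T,\eta).$$

These are positive integers, since $M$ contains minimizing segments of every length. Splitting segments gives $N(T+T')\le N(T)N(T')$. Hence, along integers $T$, the limit $h=\lim T^{-1}\log N(T)$ exists and $N(T)\ge e^{hT}$.

**Proposition 3.1.** $h\le v(M)$.

*Proof.* Suppose that $h>v=v(M)$. Set
$$w=3d+11,\qquad m=2w(d+5),\qquad r=2m.$$
Choose $\varepsilon>0$ with $\varepsilon(1+r2^r)<h-v$. Let $R$ be a large absolute constant. We will take $n$ large, and all implied constants are independent of $n$.

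For large $n$, we have $D:=N(n)\le e^{(h+\varepsilon)n}$, and every ball of radius $n+2$ in $M$ contains at most $V:=e^{(v+\varepsilon)n}$ points of $\Gamma\backslash P$. Choose $0<\eta\le e^{-rn}$ with $N(n,\eta)=D$. Choose $\tau$ and $p_0$ realizing $N(rn,\eta)$.

Draw an edge $p\to q$ on $P$ whenever a segment of length $n$ and slack at most $\eta$ starts within $1$ of $p$ and ends within $1$ of $q$. Let $\mathcal G$ be the quotient directed multigraph under the free action of $\Gamma$. From each vertex there are at most $D$ edges, with at most $V$ distinct targets.

Call a path of length $r$ in $\mathcal G$ *admissible* if its lifts $(q_0,\dots,q_r)$ satisfy $\rho(q_i,c(in))\le1$ for all $i$, for some unit speed segment $c:[0,rn]\to\mathbb H$ of slack at most $\eta$. At least $\delta_0D^r$ admissible paths start at the image of $p_0$, where $\delta_0=e^{-\varepsilon rn}$.

Two edges with the same source and target are *separated* if both of the following hold:

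- their lifts with a common source have targets at least $R$ apart;
- their lifts with a common target have sources at least $R$ apart.

By uniform discreteness, each edge fails to be separated from at most $C_R$ parallel edges.

**Step 1: a cube of admissible paths.** We find separated pairs $e_i^0,e_i^1$, for $1\le i\le r$, such that all $2^r$ concatenations are admissible. This is a variant of Erdős's box argument [Er].

Put $\delta_{i+1}=\delta_i^2/13$. Suppose that $i$ pairs have been chosen. Suppose also that there is a set $X$ of at least $\delta_iD^{r-i}$ continuations, each of which completes all $2^i$ initial paths to admissible paths.

For an edge $e$, let $X(e)=\{f:ef\in X\}$. At least $\delta_iD/2$ edges satisfy
$$|X(e)|\ge\tfrac12\delta_iD^{r-i-1}.$$
Among these, at least $\delta_iD/(2VC_R)$ are parallel and pairwise separated. We have $D\ge e^{hn}$ and $\delta_i^2\ge c\,e^{-\varepsilon r2^rn}$ with $c=c(r)>0$. So for large $n$ we can select $k=\lceil4/\delta_i\rceil\le5/\delta_i$ such edges.

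Their sets $X(e)$ lie in a common set of size at most $D^{r-i-1}$, and their sizes sum to at least $2D^{r-i-1}$. By inclusion–exclusion, two of them intersect in at least
$$2k^{-2}D^{r-i-1}\ge\delta_{i+1}D^{r-i-1}$$
paths. This completes the induction.

**Step 2: cross-ratios.** Lift $e_1^0\cdots e_r^0$ to $(p_0,\dots,p_r)$. Consider the path obtained by switching only the $j$th edge. Let $a_j$ be the initial vertex of its lift ending at $p_r$, and let $b_j$ be the terminal vertex of its lift starting at $p_0$. For $m<i,j\le m+w$, put
$$K_{ji}=\frac{\langle a_j,b_i\rangle\langle p_0,p_r\rangle}{\langle a_j,p_r\rangle\langle p_0,b_i\rangle}\asymp e^{\rho(a_j,b_i)-rn}.$$
With $\zeta=e^{-(m-4w)n}$, we claim that for large $n$:

- (i) $K_{ji}=O(e^{2wn})$ for all $i,j$;
- (ii) $K_{ji}\ge2$ if $j=i+2$;
- (iii) $K_{ji}=1+O(\zeta)$ if $j<i$.

For (i), apply the triangle inequality along $a_j,p_j,p_{i-1},b_i$.

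For (ii), separation implies that $[p_0,b_i]$ and $[p_0,p_r]$ are at least $R-O(1)$ apart at time $in$, with an absolute error. For large $R$, thinness of triangles bounds the Gromov product $(b_i|p_r)_{p_0}$ by $in$. This and the symmetric argument from $p_r$ give
$$\rho(b_i,p_r)\ge2(r-i)n-4,\qquad \rho(a_j,p_0)\ge2(j-1)n-4.$$
For $j=i+2$, the sum of these distances is at least $2rn+2n-8$. The four-point inequality bounds that sum by
$$\max\{\rho(a_j,b_i)+\rho(p_0,p_r),\ \rho(a_j,p_r)+\rho(p_0,b_i)\}+O(1).$$
The second entry is $2rn+O(1)$. Hence $\rho(a_j,b_i)\ge rn+2n-O(1)$, proving (ii).

For (iii), the path with both edges $j$ and $i$ switched has a lift from $a_j$ to $b_i$. So each of the four pairs in $K_{ji}$ is within distance $1$ of the endpoints of a segment of length $rn$ and slack at most $\eta$.

We first show that moving the four points by at most $1$ changes $\log K_{ji}$ by $O(\zeta)$. Put $o=p_m$. For $a$ within $1$ of $p_0$ or $a_j$, and $b$ within $1$ of $p_r$ or $b_i$, the following hold up to $O(1)$:
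$$\rho(a,b)=2mn,\qquad mn\le\rho(o,a)\le(m+2w)n,\qquad (m-2w)n\le\rho(o,b)\le mn.$$
In Klein coordinates $\hat a,\hat b$ centred at $o$, it follows that
$$1-\hat a\cdot\hat b=\frac{\langle a,b\rangle}{\langle a,o\rangle\langle b,o\rangle}\ge c\,e^{-2wn}.$$
A unit ball at distance $t$ from $o$ has Euclidean diameter $O(e^{-t})$. So $\log(1-\hat a\cdot\hat b)$ varies by $O(\zeta)$ as $a$ and $b$ range over their unit balls. Since $\log K_{ji}$ is an alternating sum of four such terms, the assertion follows.

Also, both before and after moving the points,
$$\log K_{ji}=S(a_j,b_i)+S(p_0,p_r)-S(a_j,p_r)-S(p_0,b_i)+O(\zeta),$$
because the values of $\tau$ cancel. Moving the points so that the first two slacks are at most $\eta$ gives $\log K_{ji}\le O(\zeta)$. Moving them so that the last two are at most $\eta$ gives $\log K_{ji}\ge-O(\zeta)$. This proves (iii).

**Step 3: rank.** For $1\le k\le d+3$, put $i_k=m+3k$ and $j_k=i_k+2$. The matrix $(K_{j_ki_l})_{k,l}$ consists of inner products of vectors in $\mathbb R^{d+1}$. Thus $(K_{j_ki_l}-1)_{k,l}$ has rank at most $d+2$, and its determinant is zero.

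By (ii), the diagonal term of this determinant is at least $1$. Every other term contains an entry with $k<l$. By (i) and (iii), each such term is $O(\zeta e^{2w(d+2)n})=O(e^{-2wn})$. This is a contradiction for large $n$. ∎

### The upper bound

Fix $o\in\mathbb H$ and take $\tau=\rho(\Gamma o,\cdot)$. Every ray from $o$ to $\Lambda_{\rm nh}$ has finite total slack. Given $s>v(M)$, Proposition 3.1 provides $n$ and $\eta$ with $N(n,\eta)\le e^{sn}$.

Let $\Lambda_k$ be the set of endpoints of rays from $o$ whose slack after time $kn$ is at most $\eta$. At time $jn$, for $j\ge k$, these rays lie within $1$ of a set of $O_k(e^{sjn})$ points. Thus $\Lambda_k$ is covered by $O_k(e^{sjn})$ sets of diameter $O(e^{-jn})$, and its upper box dimension is at most $s$. The sets $\Lambda_k$ cover $\Lambda_{\rm nh}$, so $\dim_P\Lambda_{\rm nh}\le s$.

### The lower bound

Now let $M$ be a regular cover of $M_0$. We use a covering argument in the style of Furstenberg [Fu]. Fix a closed ball $Y$ centred at $o$ with $\Gamma_0Y=\mathbb H$. Call a segment or ray in $\mathbb H$ *minimizing* if its projection minimizes distance in $M$. This property is $\Gamma_0$-invariant. The endpoints of minimizing rays starting in $Y$ form a compact set $Z\subset\Lambda_{\rm nh}$.

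There is a constant $C$ such that rays from $Y$ ending in a given disc of radius $e^{-t}$ lie, at time $t$, in one open ball of radius $C$. There is a constant $C'$ such that every ball of radius $C$ is covered by $C'$ translates of $Y$ under $\Gamma_0$.

Given $s>\dim_HZ$, cover $Z$ by finitely many discs of radii $e^{-t_i}$ with $C'\sum e^{-st_i}<1/2$. Let $O_i$ be the corresponding open balls. By compactness, there is $L\ge\max t_i$ such that every minimizing segment from $Y$ of length at least $L$ is in $O_i$ at time $t_i$, for some $i$.

Let $J(T)$ be the volume of the set of terminal points of minimizing segments from $Y$ of length at most $T$, with $J(T)=0$ for $T<0$. Then
$$J(T)\le J(L)+C'\sum_iJ(T-t_i).$$
So $u(T)=\sup_{t\le T}e^{-st}J(t)$ satisfies $u(T)\le J(L)+u(T)/2$. This gives $J(T)\le2J(L)e^{sT}$. Every ball of radius $T$ in $M$ has volume at most $J(T)$, so $v(M)\le s$. Since $\dim_H\le\dim_P$, Theorem B follows. ∎

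## 4. Proof of Theorem A

From now on, $\Gamma_0/\Gamma$ is abelian.

### Closed orbits and triple ratios

Distinct lifts of a closed orbit $\mu\subset T^1M_0$ are uniformly separated in $T^1\mathbb H$. Hence $\mu$ has arbitrarily small compact *isolating neighbourhoods* $U$: every orbit segment in $U$ lifts to a segment following a single lift of $\mu$. In particular, a forward orbit contained in $U$ is asymptotic to $\mu$. The next lemma is the standard Butler–McGehee argument.

**Lemma 4.1.**

1. *Suppose that orbit segments $\sigma_k$ start outside $U$ and that their terminal points approach $\mu$. Then they accumulate on a point outside $\mu$ that is forward asymptotic to $\mu$. The time-reversed statement also holds.*
2. *A compact invariant set consisting of periodic points is a finite union of closed orbits.*

*Proof.* For 1, take a limit of the last points of $\sigma_k$ on $\partial U$. The remaining lengths tend to infinity because $\mu$ is invariant. So the forward orbit of the limit stays in $U$.

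For 2, infinitely many closed orbits would accumulate at a point of some closed orbit $\mu$ in the set. None of them except $\mu$ is contained in $U$. Part 1 then gives a nonperiodic point in the set. ∎

Call a nonempty compact invariant set $\Omega\subset T^1M_0$ *branched* if, for every closed orbit $\mu\subset\Omega$, the set $\Omega\setminus\mu$ contains a point forward asymptotic to $\mu$ and a point backward asymptotic to $\mu$. Write $\widetilde\Omega$ for its preimage in $T^1\mathbb H$.

For $a,b,c\in T^1\mathbb H$, define the *triple ratio*
$$[a,b,c]=\tfrac18\langle a^-,b^+\rangle\langle b^-,c^+\rangle\langle c^-,a^+\rangle.$$
It is continuous and isometry invariant. It is unchanged by flowing any one argument, and $[a,a,a]=1$.

**Lemma 4.2.** *If $\Omega$ is branched, triple ratios on $\widetilde\Omega$ take values different from $1$ and arbitrarily close to $1$.*

*Proof.* Choose $z\in\widetilde\Omega$ above a minimal subset $\mu$. By recurrence, there are $t_k\to\infty$ and $\gamma_k\in\Gamma_0\setminus\{1\}$ with $\gamma_kg_{t_k}z\to z$.

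We claim that there are $b,c\in\widetilde\Omega$ arbitrarily close to $z$ with $b^-\notin\mathbb Rz^-$ and $c^+\notin\mathbb Rz^+$. If $\mu$ is a closed orbit, lift the asymptotic orbits given by branching, flow along them towards the axis of $z$, and translate back along that axis. If $\mu$ is not a closed orbit, no nontrivial element of $\Gamma_0$ fixes an endpoint of $z$, so we may take $b=c=\gamma_kg_{t_k}z$.

Give $\{z^+,z^-\}^\perp\cong\mathbb R^{d-1}$ the dot product $-\langle\cdot,\cdot\rangle$. Define $n=n_z(b)$ and $u=u_z(c)$ in this space by
$$b^-\in\mathbb R_+(z^-+2n+|n|^2z^+),\qquad c^+\in\mathbb R_+(z^++2u+|u|^2z^-).$$
Direct calculation gives $n_{g_tz}=e^{-t}n_z$ and $u_{g_tz}=e^tu_z$, as well as
$$[z,b,c]=[z,b,z]\,[z,c,z]\,\big(1-2\,n\cdot u+|n|^2|u|^2\big).\tag{1}$$

Suppose the lemma is false, and fix $b,c$ as above very close to $z$. Put $b_k=\gamma_k^{-1}b$, $c_k=\gamma_k^{-1}c$, $n_k=n_z(b_k)$ and $u_k=u_z(c_k)$. Then
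$$e^{-t_k}|n_k|\to|n_z(b)|\ne0,\qquad e^{t_k}|u_k|\to|u_z(c)|\ne0.$$
Also $[z,b_k,z]\to[z,b,z]$ and $[z,c_k,z]\to[z,c,z]$, and both limits are close to $1$.

For large $i,j$ with $t_j\le t_i$, the product $|n_j||u_i|$ is small. So all three triple ratios in (1), applied to $b_j$ and $c_i$, are close to $1$. By assumption they equal $1$. Writing $u^*=u/|u|^2$, we obtain
$$n_j^*\cdot u_i^*=\tfrac12\qquad(t_j\le t_i).$$
For $t_j>t_i$, Cauchy–Schwarz gives $n_j^*\cdot u_i^*=O(e^{t_i-t_j})$.

Choose $d$ widely spaced times. The resulting $d\times d$ matrix $(n_j^*\cdot u_i^*)$ is arbitrarily close to a fixed triangular matrix with diagonal $1/2$, so it is invertible. But its rank is at most $d-1$, a contradiction. ∎

### A dichotomy for limit points

Fix $x\in\mathcal Q$ and put $E=\overline{\Gamma x^+}$, so that $0\notin E$. Given $y^+\in E$, choose $z_n\to y$ in $T^1\mathbb H$ with $z_n^+=\gamma_nx^+$ and $\gamma_n\in\Gamma$. Let $\bar z_n$ be the projection to $T^1M_0$.

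Let $\Omega^*$ be the set of points of $T^1M_0$ each of whose open neighbourhoods $O$ satisfies
$$\limsup_n\operatorname{Leb}\{t\ge0:g_t\bar z_n\in O\}=\infty.$$
This set is nonempty, compact and invariant.

**Proposition 4.3.** *If $\Omega^*$ contains a nonperiodic point $w$, then $[1,\infty)y^+\subset E$.*

*Proof.* Fix $k$. For any $L$, there are arbitrarily large $n$ for which the forward orbit of $\bar z_n$ contains $L$ segments with these properties:

- each has length at least $k$ and both endpoints within $1/k$ of $w$;
- they are separated in time from each other, and from time $0$, by at least $k$.

The space of compact subsets of $T^1M_0$ is compact. So for large $L$, some $k$ of these segments are pairwise within Hausdorff distance $1/k$. Choose such segments $\sigma_{k,1},\dots,\sigma_{k,k}$, in time order, on the orbit of $\bar z_{n_k}$, where $n_k\to\infty$.

Along a subsequence, $\sigma_{k,j}$ converges for every $j$ to one compact set $\Omega$. This set contains the whole orbit of $w$. Its other points are limits of points increasingly far from the ends of the segments, so $\Omega$ is invariant. By Lemma 4.1(1), it is branched.

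Take any $a_1,\dots,a_{3m}\in\widetilde\Omega$, and put $a_0=y$. Using one point from each of $\sigma_{k,1},\dots,\sigma_{k,3m}$, choose times $t_j$ and elements $h_j\in\Gamma_0$, depending on $k$, with $t_0=0$ and $h_0=1$, such that
$$h_j^{-1}g_{t_j}z_{n_k}\to a_j,\qquad t_j-t_{j-1}\to\infty.$$
Put $f_j=h_{j-1}^{-1}h_j$. By Lemma 2.2,
$$e^{-(t_j-t_{j-1})}f_j\to F_j:=\tfrac12\langle a_j^-,\cdot\rangle a_{j-1}^+.$$
We also have $e^{t_{3m}}h_{3m}^{-1}z_{n_k}^+\to a_{3m}^+$.

In the product $h_{3m}=f_1\cdots f_{3m}$, interchange $f_{3i-1}$ and $f_{3i}$ for every $i$. Call the result $h'$. Since the deck group is abelian, $h'h_{3m}^{-1}\in\Gamma$. We have $F_1F_3F_2a_3^+=[a_1,a_2,a_3]a_0^+$, and likewise in each later block of three. Therefore
$$h'h_{3m}^{-1}z_{n_k}^+\longrightarrow\prod_{i=1}^m[a_{3i-2},a_{3i-1},a_{3i}]\;y^+.$$

Thus $E$ contains $sy^+$ for every finite product $s$ of triple ratios on $\widetilde\Omega$. None of these ratios is less than $1$, since $0\notin E$. By Lemma 4.2, their products are dense in $[1,\infty)$. ∎

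**Proposition 4.4.** *If all points of $\Omega^*$ are periodic, then $x$ is eventually periodic, and $y^+$ belongs to a countable set depending only on $x$.*

*Proof.* By Lemma 4.1(2), $\Omega^*$ is a finite union of closed orbits. Let $U$ be a disjoint union of isolating neighbourhoods of them. Choose an open set $O\supset\Omega^*$ with $g_tO\subset U$ for $|t|\le1$.

By compactness of the complement of $O$, the forward orbits of $\bar z_n$ spend uniformly bounded time outside $O$ for large $n$. So the times at which they lie outside $U$ are covered by boundedly many unit intervals.

After passing to a subsequence, there are a fixed $r\ge0$ and times $0=t_0<\dots<t_r$ depending on $n$, with consecutive gaps tending to infinity, such that every time outside $U$ is within a bounded distance of some $t_j$. We may assume that $\bar z_n$ follows a fixed closed orbit $\mu_j$ between $t_{j-1}$ and $t_j$, and a fixed closed orbit $\mu_{r+1}$ after $t_r$. In particular, $x$ is eventually periodic.

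Fix lifts $A_j$ of $\mu_j$, with $A_{r+1}$ ending at the endpoint of $x$. Let $\theta_j$ generate the stabilizer of $A_j$ in $\Gamma_0$, translating forward by $\ell_j$. Choose $h_j\in\Gamma_0$ such that $z_n$ follows $h_jA_j$ on the $j$th interval and $h_jo$ is at bounded distance from $z_n(t_{j-1})$.

For $j\le r$, put $k_j=\lfloor(t_j-t_{j-1})/\ell_j\rfloor$. Then $h_j\theta_j^{k_j}o$ is at bounded distance from $z_n(t_j)$. By discreteness, after passing to another subsequence,
$$h_1=\alpha_0,\qquad h_{j+1}=h_j\theta_j^{k_j}\alpha_j,$$
with each $\alpha_j$ independent of $n$. The element $h_{r+1}^{-1}\gamma_n$ fixes the forward endpoint of $A_{r+1}$, so it is a power of $\theta_{r+1}$. Hence
$$\gamma_n=\alpha_0\theta_1^{k_1}\alpha_1\cdots\theta_r^{k_r}\alpha_r\theta_{r+1}^{k_{r+1}}.\tag{2}$$

The vector $(h_{r+1}^{-1}g_{t_r}z_n)^+=e^{t_r+k_{r+1}\ell_{r+1}}x^+$ stays in a compact subset of $\mathcal C$. Thus $s_n=\sum_{j=1}^{r+1}k_j\ell_j$ is bounded, and we may assume that $s_n\to s$. Put $\Pi_j=\lim_{k\to\infty}e^{-k\ell_j}\theta_j^k$. Then (2) gives
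$$y^+=e^s\,\alpha_0\Pi_1\alpha_1\cdots\Pi_r\alpha_r\,x^+.\tag{3}$$

It remains to restrict $s$. Let $(m_j)$ be the difference of the exponent vectors in (2) for two indices $n'$ and $n''$. By commutativity, $\prod\theta_j^{m_j}\in\Gamma$. So for any $N\in\mathbb Z$, replacing each $k_j$ by $k_j+Nm_j$ in (2) again gives elements of $\Gamma$. Letting $n\to\infty$ yields
$$e^{N(s_{n'}-s_{n''})}y^+\in E\qquad\text{for all }N\in\mathbb Z.$$
Since $0\notin E$, the sequence $s_n$ is constant. Thus $s\in\sum\mathbb Z\ell_j$, and there are only countably many expressions (3). ∎

### Conclusion of the proof

Let $E^*=\{u\in E:[1,\infty)u\subset E\}$. This set is closed and $\Gamma$-invariant, and $[1,\infty)E^*=E^*$. By Lemma 2.1, it is empty or corresponds to a uniform horoball. By Propositions 4.3 and 4.4, $E\setminus E^*$ is countable, and it is empty if $x$ is aperiodic. Lemma 2.1 also gives
$$\mathcal H(B_x)=\bigcup_{t\ge0}g_t\overline{W(x)}.\tag{4}$$
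This proves part 1, and all of part 2 except its last assertion.

For that assertion, let $y\in\mathcal H(B_x)$ be aperiodic. By (4), $g_{-t}y\in\overline{W(x)}$ for some $t\ge0$. Part 1 then gives $y\in\overline{W(g_{-t}y)}\subset\overline{W(x)}$.

For part 3, the closure determines $B_x=f_E$. Conversely, suppose that $B_x=B_y$. By (4), there are $s,s'\in(0,1]$ with $sy^+\in\overline{\Gamma x^+}$ and $s'x^+\in\overline{\Gamma y^+}$. Then $(ss')^kx^+\in E$ for all $k\ge1$. This forces $s=s'=1$, so the closures agree.

For part 4, a countable union of horospheres has dimension $d-1$, and a uniform horoball has dimension at least $d$. Finally, $\overline{W(x)}\subset\mathcal Q$, and $\mathcal Q$ lifts to $\mathbb H\times\Lambda_{\rm nh}$. This set has dimension $d$ by Theorem B. ∎

## 5. Proof of Theorem C

Slack is now computed using the function $\tau$ associated with $\varphi$. It is well defined for orbit segments in $T^1M_0$.

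**Lemma 5.1.** *Suppose there are closed pseudo-orbits based at $w$, made of segments of length at least $1$, whose total slack plus total jump length tends to zero. Then $w\in\omega(y)$ for some $y\in\mathcal Q_\varphi$.*

*Proof.* Concatenate a subsequence for which these totals have a small finite sum. By the shadowing lemma, a lift of the resulting pseudo-orbit stays at bounded distance from a geodesic ray $y$. It is asymptotic to $y$ because the jumps tend to zero, so $w\in\omega(y)$. The triangle inequality for $S$ and the bound $S\le2\rho$ show that $y$ has finite slack. ∎

### Part 1

There are closed geodesics whose ratio of slack to length tends to zero. Taking limits of long subsegments with small slack shows that $\mathcal L$ is nonempty.

Apply Proposition 3.1 to $\ker\varphi\backslash\mathbb H$, which has $v=0$, and to the functions $\pm\tau$. Lift the vectors of $\mathcal L$ to a fixed compact set. Classify them by net points near their positions at times $\pm T$. There are $e^{o(T)}$ classes.

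By exponential convergence of geodesics, any two vectors $a,b$ in one class admit a shift $|s|\le3$ with
$$\operatorname{dist}(g_{t+s}a,g_tb)=O(e^{|t|-T})\qquad(|t|\le T).\tag{5}$$
Taking $t=0$ covers $\mathcal L$ by $e^{T+o(T)}$ balls of radius $O(e^{-T})$. So its box dimension is $1$. Taking $0\le t\le T/2$ gives spanning sets of size $e^{o(T)}$ at each fixed precision. So its entropy is zero.

If $y\in\mathcal Q_\varphi$, the slack of its tails tends to zero, and hence $\omega(y)\subset\mathcal L$. The flow on an $\omega$-limit set is chain recurrent. Therefore $\omega(y)\subset\lambda_\varphi$.

Conversely, let $w\in\lambda_\varphi$. Choose $w=w_0,w_1,\dots,w_k=w$ in $\mathcal L$ and times $T_i\ge4$ with $\operatorname{dist}(g_{T_i}w_i,w_{i+1})<e^{-T}$. Shorten this chain, starting from $w_0$, as follows. After flowing from $w_i$, jump to the last $w_j$ in the class of $w_{i+1}$. By (5), changing $T_i$ by at most $3$ makes this jump $O(e^{-T})$.

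Each class is a target at most once. The total jump length is therefore at most $e^{-T+o(T)}$, and the total slack is zero. Lemma 5.1 applies. ∎

### Part 2

We use Burago's bounded distance theorem [Bu, CS]: for a free, properly discontinuous, cocompact isometric action of $\mathbb Z^k$ on a Riemannian manifold, orbit distances differ from the stable norm by a bounded amount.

Here the stable norm is $\|\gamma\|=\lim\rho_M(o,\gamma^no)/n$. Its dual unit ball is $\mathcal K$, because $\|\gamma\|\le\ell(\gamma)$ and every $\psi\in\mathcal K$ satisfies $\psi(\gamma)\le\rho_M(o,\gamma o)$. Applying the theorem to a finite index free abelian subgroup of the deck group gives
$$\rho_M(\alpha o,\gamma o)=\max_{\psi\in\mathcal K}\big(\psi(\gamma)-\psi(\alpha)\big)+O(1).$$
Take $\gamma=\theta^n$, subtract $n\ell(\theta)$, and let $n\to\infty$. Since $B_x$ is finite, $F$ is nonempty, and uniformly in $\alpha\in\Gamma_0$,
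$$B_x(\alpha o)=-\min_{\psi\in F}\psi(\alpha)+O(1).\tag{6}$$

Suppose that $\lambda_\varphi$ is not a finite union of closed orbits. By Lemma 4.1(2) and part 1, there is an aperiodic $y\in\mathcal Q_\varphi$. Lift it, and choose $\alpha_t\in\Gamma_0$ with $\alpha_to$ at bounded distance from $y(t)$.

The affine functions $\psi\mapsto t-\psi(\alpha_t)$ are uniformly bounded below on $F$, and they are bounded at the relative interior point $\varphi$. So they are uniformly bounded on $F$. By (6), there is $C\ge0$ with $B_x(y(t))+t\le C$ for all $t\ge0$. Thus $g_Cy\in\mathcal H(B_x)$. By Theorem A(1) and A(2), $\overline{W(x)}$ contains a uniform horoball, so it is not a countable union of horospheres.

Conversely, suppose that $\overline{W(x)}$ is not a countable union of horospheres. By Proposition 4.4, the hypothesis of Proposition 4.3 holds for some sequence $z_n\to y$ and some nonperiodic $w$. The total slack of the ray $z_n$ is
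$$\tau(z_n(0))+\lim_{t\to\infty}\big(t-\tau(z_n(t))\big).$$
The limit is the same as for $x$, since $z_n^+\in\Gamma x^+$. It is finite because $\varphi(\theta)=\ell(\theta)$. So these slacks are uniformly bounded.

One of the $k$ segments $\sigma_{k,j}$ in the proof of Proposition 4.3 therefore has slack $O(1/k)$. Both its endpoints are within $1/k$ of $w$. By Lemma 5.1 and part 1, the nonperiodic point $w$ belongs to $\lambda_\varphi$. ∎

**Proof of Corollary D.** By [FLM1, §6], $\mathcal Q$ is the preimage of $\mathcal Q_\varphi\cup\mathcal Q_{-\varphi}$. Also, $\lambda_{-\varphi}$ is the reversal of $\lambda_\varphi$. If $\lambda_\varphi$ is a multicurve, Theorem C(1) shows that every $x\in\mathcal Q$ is eventually periodic, and Theorem C(2) applies. Otherwise, apply Theorem A(1) to aperiodic vectors, and Theorems A(2) and C(2) to eventually periodic ones. The dimension follows from Theorem A(4). ∎

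### An example in dimension three

Aperiodic quasi-minimizing rays do occur when $d=3$. Let $G$ be the reflection group of the right-angled dodecahedron. Let $\Pi$ be the plane of one face, and let $G'$ be generated by the reflections in the five adjacent faces. Following Scott's reflection trick, fold $\mathbb H^3$ onto the convex union of the chambers adjacent to $\Pi$, and then project to $\Pi$. This gives a 1-Lipschitz retraction of $M_0=[G,G]\backslash\mathbb H^3$ onto the surface $\Sigma=[G',G']\backslash\Pi$. Hence the homology cover of $\Sigma$ embeds isometrically in an abelian cover of $M_0$.

That homology cover has an aperiodic quasi-minimizing ray. Otherwise, by Theorem C(1), every $\lambda_\varphi$ on $\Sigma$ would be a simple multicurve. Every real homology class is represented by an invariant measure on some $\lambda_\varphi$ [Ma]. So $H_1(\Sigma;\mathbb R)$ would be a countable union of isotropic subspaces, which is impossible.

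I do not know whether aperiodic quasi-minimizing rays occur in any $\mathbb Z$-cover with $d\ge3$.
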